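\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[A B\'ezout inequality for singularities]{A B\'ezout inequality for singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the codimension of a generic singularity of mean curvature flow is controlled by its entropy alone. If an $n$-dimensional shrinker with entropy $\lambda$ is stable in a Euclidean space that it does not span, then it lies in a subspace of dimension at most $n+(2\lambda)^C$. The constant $C$ is universal, and there is no assumption on dimension or topology. This follows from a bound for all shrinkers with a spectral gap, where the gap plays the part of irreducibility in B\'ezout's theorem.

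We also find an open set of closed $3$-manifolds in $\RR^5$ whose flows are singular at every time in an interval, with non-cylindrical singularities that have less entropy than the circle. Thus, a conjectured classification of low entropy shrinkers fails once singular tangent flows are allowed.
\end{abstract}

\maketitle

\section{Introduction}

A projective variety of dimension $n$ and degree $d$ spans a linear space of dimension less than $(n+1)\,d$. When the variety is irreducible, B\'ezout's theorem gives much more: the span has dimension less than $n+d$, so the codimension is bounded by the degree no matter what $n$ is; see corollary 18.12 in \cite{Ha}. Colding and Minicozzi, \cite{CM2}, proved a counterpart of the first statement for mean curvature flow (MCF), with entropy in place of degree. We prove a counterpart of the second.

The Gaussian area and the entropy, \cite{CM1}, of $\Sigma^n\subset\RR^N$ are
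\begin{align}
F(\Sigma)=(2\pi)^{-\frac n2}\int_\Sigma \e^{-\frac{|x|^2}{2}}\,,\qquad
\lambda(\Sigma)=\sup_{y,\,t>0}F_{y,t}(\Sigma)\,,
\end{align}
where $F_{y,t}(\Sigma)=F\big((\Sigma-y)/\sqrt t\big)$. Singularities of MCF are modeled on the critical points of $F$, which solve $\Delta x=-x^\perp$. The drift Laplacian is $\cL=\Delta-\nabla_{x^T}$, and the coordinate functions satisfy $\cL\,x_i=-x_i$. This normalization differs from that of \cite{CM2} by a dilation, which doubles the eigenvalues and preserves the entropy.

By a \emph{shrinker} we mean a smooth connected immersed solution with finite entropy that carries compactly supported Lipschitz functions $0\le\eta_j\le1$ with
\begin{align}\label{e:cutoff}
\eta_j\to1\text{ pointwise and }\int_\Sigma|\nabla\eta_j|^2\,\e^{-\frac{|x|^2}{2}}\to0\,.
\end{align}
This holds when $\Sigma$ is complete. It also allows singular sets of zero capacity, such as the vertex of a minimal cone of dimension at least two. As in section 7 of \cite{CM1}, integration by parts gives $\lambda(\Sigma)=F(\Sigma)$. Let $\mu_1\le1$ be the first nonzero eigenvalue of $-\cL$.

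\subsection{Bounds for the codimension}

By \cite{CM2}, a complete shrinker lies in a subspace of dimension $C_n\,\lambda(\Sigma)$. For minimal submanifolds of spheres this goes back to Cheng-Li-Yau, \cite{CLY}. Recent refinements include \cite{GL}, \cite{WX} and, for closed shrinking surfaces, Wang's bound $\frac{27}{4}\lambda-3$ in \cite{Wa}. These estimates do not bound the codimension uniformly in $n$, and some hypothesis is needed for that: two transverse $n$-planes in $\RR^{2n}$ have entropy two and codimension $n$. This example is reducible, which is reflected in a second zero eigenvalue. Our main result is that a spectral gap is all that is needed.

\begin{Thm}\label{t:main}
There is a universal constant $C$ with the following property. If $\Sigma^n\subset\RR^N$ is a shrinker with entropy $\lambda$ and $\mu_1\ge\delta>0$, then the eigenvalue $1$ has multiplicity at most
\begin{align}
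n+(2\lambda)^{C/\delta^4}\,.
\end{align}
In particular, $\Sigma$ lies in a linear subspace of at most this dimension.
\end{Thm}

Stability gives the gap for free. Recall from \cite{CM1}, \cite{ALW} that $\Sigma$ is \emph{$F$-stable} in $\RR^N$ if every compactly supported normal variation can be accompanied by a variation of $(y,t)$ so that $F_{y,t}$ has nonnegative second derivative. We call $\Sigma$ \emph{generic} if it is the product of an $F$-stable shrinker with a Euclidean factor, possibly trivial. These are the models for singularities that cannot be perturbed away.

\begin{Cor}\label{c:generic}
If $\Sigma^n\subset\RR^N$ is generic and does not span $\RR^N$, then it lies in a linear subspace of dimension at most $n+(2\,\lambda(\Sigma))^C$.
\end{Cor}

For complete $\Sigma$, the second hypothesis is automatic once $N>C_n\,\lambda(\Sigma)$, by \cite{CM2}. Generic hypersurfaces are planes, spheres and cylinders in the smooth embedded case, \cite{CM1}. No such list is known in higher codimension, where Braxton-Lee-Zhu, \cite{BLZ}, found a stable M\"obius band. The closest earlier result is \cite{CM3}, which bounds the entropy and codimension of closed generic surfaces in terms of the genus.

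Theorem \ref{t:main} also applies to minimal submanifolds of spheres. It turns the multiplicative dependence on the dimension in \cite{CLY} into an additive one.

\begin{Cor}\label{c:sphere}
Let $M^n$ be a closed connected minimal submanifold of a unit sphere with volume $\Lambda\,\Vol(\Sp^n)$ and first eigenvalue at least $\delta\,n$. Then the eigenvalue $n$ has multiplicity at most $n+(2\Lambda)^{C/\delta^4}$ for a universal $C$.
\end{Cor}

This covers immersions by first eigenfunctions, where $\delta=1$. It also covers all embedded minimal hypersurfaces, where $\delta=\frac12$ by Choi-Wang, \cite{CW}.

\subsection{Low entropy singularities}

It is conjectured in \cite{CM2} that, for $n\le4$ and in any codimension, shrinkers with entropy at most $\lambda(\Sp^1)=\sqrt{2\pi/\e}\approx1.52$ are planes, spheres or cylinders. The restriction on $n$ there comes from the cone over $\Sp^2\times\Sp^2$. However, the Veronese surface $\RP^2\subset\Sp^4$ has area $6\pi$, so the cone over it is a $3$-dimensional shrinker with entropy $\frac32$. The next theorem shows that this is not an artifact: such singularities arise from smooth data and survive perturbation.

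A Brakke flow is \emph{unit-regular} if it is smooth near each point of Gaussian density one. It \emph{starts from} $M$ if it agrees with the classical flow of $M$ for a short time. Elliptic regularization produces such flows; see \cite{I}, \cite{W2}, \cite{SW}.

\begin{Thm}\label{t:persist}
There are a nonempty open set of smooth closed embedded $3$-manifolds in $\RR^5$ and an interval $I$ so that every unit-regular integral Brakke flow starting from one of them satisfies:
\begin{enumerate}
\item At every time in $I$ there is a singular point with density less than $\lambda(\Sp^1)$.
\item At almost every time in $I$, one of these points has a tangent flow that is not a plane, a round sphere or a round cylinder.
\end{enumerate}
\end{Thm}

The obstruction is that $\RP^2$ does not bound. This use of cobordism is classical for area minimizers, and it appears for the Willmore energy in Bernstein-Ketover, \cite{BK}.

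\subsection{Conjectures}

Theorem \ref{t:persist} does not decide the low entropy conjecture for \emph{smooth} shrinkers. Nor do we settle the conjecture in \cite{CM2} that the round sphere has least entropy among closed shrinkers in every codimension; see \cite{Wa} for two-spheres.

The exponent that we obtain in Theorem \ref{t:main} is very large, and we expect that a bound linear in $\lambda$ holds for fixed $\delta$. The model, which is outside our class, consists of $k$ half-planes meeting along their edge in the directions of a regular simplex. It has $\mu_1=1$, entropy $\frac k2$ and codimension $k-2$.

\subsection{Idea of the proof}

On Euclidean space the gradient commutes with the heat semigroup, up to a scalar factor; see \cite{BGL}. As a result, eigenfunctions with eigenvalue one have constant gradient. On a shrinker there is no curvature bound, and commutation fails. We show that the failure is measured by a single vector field $\xi$ whose total $L^2$ energy is at most $\log\lambda$, independently of $n$. This rests on the heat kernel comparison of \cite{CLY} and on de Bruijn's identity, \cite{St}.

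Each eigenfunction that is far from linear must correlate with $\xi$. If there are many and they fluctuate independently, then a Cram\'er-Rao inequality makes $\xi$ large. The main difficulty is that they could instead fluctuate together. We rule this out by applying Brendle's logarithmic Sobolev inequality, \cite{B}, to Gaussian densities whose mean and covariance are built from the eigenfunctions. Gaussian randomization of eigenfunctions is familiar from higher order Cheeger inequalities; cf. \cite{LRTV}, \cite{Mi}.

\section{The heat kernel on a shrinker}

In the next four sections, $\Sigma^n\subset\RR^N$ is a shrinker with $\mu_1\ge\delta$ and $\lambda=F(\Sigma)$. Unmarked integrals, norms and variances are taken with respect to the probability measure
\begin{align}
d\nu=\lambda^{-1}\,(2\pi)^{-\frac n2}\,\e^{-\frac{|x|^2}{2}}\,d\mathrm{vol}\,.
\end{align}
By \eqref{e:cutoff}, compactly supported functions are dense in $W^{1,2}$. Therefore, $P_s=\e^{s\cL}$ preserves constants, and its kernel $p_s(x,y)$ with respect to $\nu$ is the increasing limit of Dirichlet kernels on compact domains. We always write $r=\e^{-s}$.

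Let $\cE$ be the space of $u\in W^{1,2}$ with $\cL\,u=-u$. We regard $\nabla u$ as a vector in $\RR^N$, so the gradient of the position vector is the tangential projection $\Pi$.

\subsection{Comparison with the Euclidean kernel}

The first lemma is the drift version of the comparison in \cite{CLY}; for closed surfaces, see \cite{Wa}.

\begin{Lem}\label{l:kernel}
We have
\begin{align}\label{e:kernel}
p_s(x,y)\le\lambda\,(1-r^2)^{-\frac n2}\exp\left(\frac{|y|^2}{2}-\frac{|y-rx|^2}{2\,(1-r^2)}\right).
\end{align}
Moreover, $\cE$ is finite dimensional and is contained in $L^4$.
\end{Lem}

\begin{proof}
For a function $G$ on $\RR^N$, the shrinker equation gives $\cL\,G=\Tr(\Pi\,D^2G)-\langle x,DG\rangle$. Apply this in the $x$ variable to
\begin{align*}
G_s(x,y)=\big(2\pi(1-r^2)\big)^{-\frac n2}\exp\left(-\frac{|y-rx|^2}{2\,(1-r^2)}\right)
\end{align*}
to get
\begin{align*}
(\partial_s-\cL)\,G_s=\frac{r^2\,|(y-rx)^\perp|^2}{(1-r^2)^2}\,G_s\ge0\,.
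\end{align*}
If $\phi\ge0$ is continuous with compact support, then $\int G_s(x,y)\,\phi(y)\,d\mathrm{vol}(y)$ is a nonnegative supersolution whose initial values are at least $\phi$. The maximum principle on compact domains shows that it is at least $P_s\phi$. This is \eqref{e:kernel}.

For orthonormal $u_a\in\cE$, Bessel's inequality gives $r^2\sum_au_a^2(x)\le p_{2s}(x,x)$. Taking $s$ large in \eqref{e:kernel}, we get $\sum_au_a^2\le c\,\e^{|x|^2/8}$, where $c$ does not depend on the $u_a$'s. Both claims follow since the entropy is finite.
\end{proof}

\subsection{Covariance of eigenfunctions}

Define a symmetric Markov operator by
\begin{align}
K_s=\frac{2}{1-r^2}\int_0^s\e^{-2t}\,P_{s-t}\,dt\,.
\end{align}
On $L^2$ we have $0\le K_s\le\Id$. Since $1-\e^{-\delta t}\ge\delta\,(1-\e^{-t})$ for $\delta\le1$, the spectral theorem gives
\begin{align}\label{e:gap}
\int f\,(f-K_sf)\ge\delta\,\frac{1-r}{1+r}\,\Var(f)\,.
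\end{align}

For $u,u'\in\cE$, the covariance of $u(y)$ and $u'(y)$ in the measure $p_s(x,y)\,d\nu(y)$ is the value at $x$ of
\begin{align*}
c_s=P_s(uu')-r^2\,uu'\,.
\end{align*}

\begin{Lem}\label{l:cov}
The function $c_s$ is in $W^{1,2}$. For $s>0$ and bounded $\phi\in W^{1,2}$,
\begin{align}\label{e:evol}
\int\phi\,\partial_sc_s=-\int\langle\nabla c_s,\nabla\phi\rangle+2r^2\int\phi\,\langle\nabla u,\nabla u'\rangle\,.
\end{align}
Consequently, $c_s=(1-r^2)\,K_s\langle\nabla u,\nabla u'\rangle$.
\end{Lem}

\begin{proof}
Test the equation for $u$ against $u\,\min(u^2,k)$ and let $k\to\infty$. This gives $3\int u^2|\nabla u|^2\le\int u^4<\infty$. Thus $u^2\in W^{1,2}$ and, by polarization, so are $uu'$ and $c_s$.

The identity $\cL(uu')=-2\,uu'+2\,\langle\nabla u,\nabla u'\rangle$ holds against compactly supported test functions. By approximation it holds against bounded $\phi\in W^{1,2}$. Since $\partial_sc_s=\cL P_s(uu')+2r^2\,uu'$, we get \eqref{e:evol}. The last claim is Duhamel's formula: for $\phi\in C^\infty_c$, differentiate $\int c_t\,P_{s-t}\phi$ in $t$ and use $c_0=0$.
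\end{proof}

\subsection{The logarithmic Sobolev inequality}

If $f\ge0$ and $\sqrt f\in W^{1,2}$, then
\begin{align}\label{e:lsi}
\int f\log f\le\frac12\int\frac{|\nabla f|^2}{f}+\left(\int f\right)\log\left(\lambda\int f\right).
\end{align}
This is the Gaussian form of Brendle's inequality, \cite{B}, in our normalization. There it is stated for positive functions on closed submanifolds of any codimension, with an extra term $\frac12\int f\,|\Delta x+x^\perp|^2$ on the right that vanishes on a shrinker.

To get \eqref{e:lsi} for $f=\phi^2$ with $\phi\in C_c^\infty$, complete a neighborhood of the support to a closed immersed submanifold of a larger Euclidean space. Approximate this by embeddings, apply \cite{B} to $\phi^2+\epsilon$, and let $\epsilon\to0$. Density and Fatou's lemma give the general case. Taking $f=1$ shows that $\lambda\ge1$.

\section{Entropy controls the failure of commutation}

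Let $\EE$ denote integration against $p_s(x,y)\,d\nu(x)\,d\nu(y)$, and $\EE_x$ integration against $p_s(x,y)\,d\nu(y)$. Lemma \ref{l:cov}, applied to the coordinates, gives
\begin{align}\label{e:covx}
\EE_x\big[(y-rx)\otimes(y-rx)\big]=(1-r^2)\,K_s\Pi\,.
\end{align}
In particular, $\EE\,|y-rx|^2=n\,(1-r^2)$. We also have $\EE\,|y|^2=\int|\Pi|^2=n$.

The central object is the $\RR^N$-valued function
\begin{align}
\xi_s(x,y)=\nabla_x\log p_s(x,y)-\frac{r\,(y-rx)}{1-r^2}\,.
\end{align}
It vanishes when $\Sigma$ is a plane.

\begin{Pro}\label{p:xi}
We have $\int_0^\infty\EE\,|\xi_s|^2\,ds\le\log\lambda$. Moreover, for almost every $s$, every $u\in\cE$ satisfies
\begin{align}\label{e:commute}
\EE_x\big[(u(y)-r\,u(x))\,\xi_s\big]=r\,(\nabla u-K_s\nabla u)(x)\,.
\end{align}
\end{Pro}

\begin{proof}
Set $H(s)=\EE\log p_s\ge0$ and $J(s)=\EE\,|\nabla_x\log p_s|^2$. The bound \eqref{e:kernel} and the two second moments above give
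\begin{align}\label{e:H}
H(s)\le\log\lambda-\frac n2\log(1-r^2)\,.
\end{align}
For fixed $y$, the function $p_s(\cdot,y)$ is a positive $L^2$ solution of the heat equation. The usual formula for the dissipation of $\int p\log p$, integrated in $y$, gives
\begin{align}\label{e:bruijn}
\int_{s_1}^{s_2}J\,ds\le H(s_1)-H(s_2)\le H(s_1)\,.
\end{align}

Fix $s$ with $J(s)<\infty$. For $\phi\in L^2$, the function $|\nabla_xp_s|\,|\phi(y)|$ is integrable, so $\EE_x[\phi(y)\,\nabla_x\log p_s]=\nabla P_s\phi(x)$. Applying this to the constants and to $u\in\cE$ gives
\begin{align}\label{e:score}
\EE_x\big[(u(y)-r\,u(x))\,\nabla_x\log p_s\big]=r\,\nabla u(x)\,.
\end{align}
By Lemma \ref{l:cov}, $\EE_x[(u(y)-r\,u(x))\,(y-rx)]=(1-r^2)\,K_s\nabla u(x)$. These two identities give \eqref{e:commute}.

Summing \eqref{e:score} over the coordinates gives $\EE\,\langle\nabla_x\log p_s,y-rx\rangle=r\,n$. Expanding the square, we get
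\begin{align*}
\EE\,|\xi_s|^2=J(s)-\frac{n\,r^2}{1-r^2}\,.
\end{align*}
The term that is subtracted is the derivative of $\frac n2\log(1-\e^{-2s})$. Hence, \eqref{e:H} and \eqref{e:bruijn} give
\begin{align*}
\int_{s_1}^{s_2}\EE\,|\xi_s|^2\,ds\le\log\lambda-\frac n2\log(1-\e^{-2s_2})\,.
\end{align*}
Let $s_1\to0$ and $s_2\to\infty$.
\end{proof}

The normal part of $\xi$ already bounds the oscillation of the tangent plane.

\begin{Cor}\label{c:tilt}
The matrix $S=\int\Pi$ satisfies $n-|S|^2\le6\,\delta^{-1}\log\lambda$.
\end{Cor}

\begin{proof}
The part of $\xi_s$ normal to $T_x\Sigma$ is $-r\,(y-rx)^\perp/(1-r^2)$. Since $\Tr K_s\Pi=n=|\Pi|^2$, it follows from \eqref{e:covx} and \eqref{e:gap} that
\begin{align*}
\EE\,|\xi_s|^2\ge\frac{r^2}{1-r^2}\int\langle\Pi,\Pi-K_s\Pi\rangle\ge\frac{\delta\,r^2}{(1+r)^2}\,\big(n-|S|^2\big)\,.
\end{align*}
Now integrate in $s$, using $\int_0^1r\,(1+r)^{-2}\,dr=\log2-\frac12>\frac16$.
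\end{proof}

\section{Large families of eigenfunctions}

In this section, $u_1,\dots,u_m\in\cE$ are orthonormal and $m\ge2$. Set
\begin{align*}
L=\tfrac12\log m\qquad\text{and}\qquad\ell=1+\log\lambda\,.
\end{align*}
Let $U=(u_1,\dots,u_m)$, let $D$ be the $m\times N$ matrix with rows $\nabla u_a$, and define
\begin{align}
Q=D\,D^T\qquad\text{and}\qquad C_s=P_s(U\otimes U)-r^2\,U\otimes U\,.
\end{align}
Then $\int U\otimes U=\int Q=\Id$, $C_s\ge0$ and $\int C_s=(1-r^2)\,\Id$. We will show that, when $L$ is much larger than $\ell$, little of the energy of $U$ lies in directions where $C_s$ is large.

\subsection{Gaussian smoothing}

Let $Z$ be a standard Gaussian vector in $\RR^m$, with law $\gamma$. Given an independent random vector $Y$ with finite second moment, let $\zeta$ be the density of $Y+Z$ with respect to $\gamma$. We also use $\EE$ for expectation in these variables. With $h$ denoting differential entropy, set
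\begin{align}\label{e:info}
\cI(Y)=h(Y+Z)-h(Z)=\frac12\,\EE\,|Y|^2-\int\zeta\log\zeta\,d\gamma\,.
\end{align}
This is nonnegative, and it is concave in the law of $Y$.

\begin{Lem}\label{l:spread}
If $|Y|^2\le L$ and $\EE\,Y\otimes Y\le\frac Lm\,\Id$, then $\int\zeta\log\zeta\,d\gamma\le\log4$.
\end{Lem}

\begin{proof}
We have $\zeta(g)=\EE\,\e^{\langle Y,g\rangle-|Y|^2/2}$. If $Y'$ is an independent copy of $Y$, then $\EE\,\langle Y,Y'\rangle^2\le L^2/m$. Separating the cases $\langle Y,Y'\rangle\le1$ and $\langle Y,Y'\rangle>1$ gives
\begin{align*}
\int\zeta^2\,d\gamma=\EE\,\e^{\langle Y,Y'\rangle}\le\e+\e^L\,\frac{L^2}{m}=\e+L^2\,\e^{-L}\le4\,.
\end{align*}
Jensen's inequality completes the proof.
\end{proof}

\subsection{Concentration of the length}

\begin{Lem}\label{l:radial}
We have $\Var|U|\le\dfrac{7\,\ell\,m}{\delta\,L}$.
\end{Lem}

\begin{proof}
Set $w=|U|^2/m$, $\alpha=\frac1m\int|\nabla|U||^2\le1$, and $v=U/|U|$ where $U\ne0$. For $g\in\RR^m$, define
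\begin{align*}
f_g=w\,\exp\big(\sqrt L\,\langle g,v\rangle-L/2\big)\,.
\end{align*}
Since $\sqrt{f_g}$ is a Lipschitz function of $U$, it is in $W^{1,2}$. Moreover, $\int f_g=\zeta(g)$ for the vector $Y=\sqrt L\,v(x)$, where $x$ has law $w\,d\nu$. This $Y$ satisfies the hypotheses of Lemma \ref{l:spread}.

Under the weight $\exp(\sqrt L\langle g,v\rangle-L/2)\,d\gamma(g)$, the vector $g$ has the law of $\sqrt L\,v+Z$. Using $\langle v,\nabla v\rangle=0$ and $|D|^2=|\nabla|U||^2+|U|^2|\nabla v|^2$, we get
\begin{align*}
\iint f_g\log f_g\,d\nu\,d\gamma&=\int w\log w+\frac L2\ge\frac L2\,,\\
\iint\frac{|\nabla f_g|^2}{f_g}\,d\nu\,d\gamma&=4\,\alpha+L\,(1-\alpha)\,.
\end{align*}
Apply \eqref{e:lsi} to $f_g$, integrate in $g$, and use Lemma \ref{l:spread}. This gives $\frac12\alpha L\le2\alpha+\log(4\lambda)$, so $\alpha\le7\,\ell/L$. The lemma follows since $\mu_1\ge\delta$.
\end{proof}

Fix $\tau\in(0,L/4]$ and set $\beta=\tau/m$. Let $x$ have law $\nu$, let $Z'$ be another independent standard Gaussian vector, and define
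\begin{align}
Y_s=\sqrt\beta\,\big(U(x)+C_s(x)^{1/2}\,Z'\big)\,.
\end{align}
Then $\EE\,Y_s\otimes Y_s=\beta\,(2-r^2)\,\Id$.

\begin{Lem}\label{l:info}
For every $s>0$ we have $\cI(Y_s)\ge\frac12\,(2-r^2)\,\tau-\epsilon$, where
\begin{align}
\epsilon=\log4+\tau\left(\frac{232\,\tau}{L}+\frac{56\,\ell}{\delta\,L}\right).
\end{align}
\end{Lem}

\begin{proof}
Let $A$ be the event $|Y_s|^2\le L$. Since $\EE\,|Y_s|^2\le2\tau\le L/2$, it has probability at least $\frac12$. Conditioned on $A$, the second moment matrix of $Y_s$ is therefore at most $4\beta\,\Id\le\frac Lm\,\Id$. Concavity of $\cI$, \eqref{e:info} and Lemma \ref{l:spread} give
\begin{align}\label{e:onA}
\cI(Y_s)\ge\frac12\,\EE\big[|Y_s|^2\,1_A\big]-\log4\,.
\end{align}

It remains to estimate the tail. Set $\rho=(|U|-\sqrt m)_+$ and $\rho'=(P_s\rho^2)^{1/2}$. Since $\int|U|\le\sqrt m$, we have $\|\rho'\|^2=\|\rho\|^2\le\Var|U|$. Also,
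\begin{align*}
(\Tr C_s)^{1/2}\le(P_s|U|^2)^{1/2}\le\sqrt m+\rho'\,.
\end{align*}
Write $|C_s^{1/2}Z'|=\chi\,(\Tr C_s)^{1/2}$. Given $x$, the variable $\chi$ has second moment at most $1$ and fourth moment at most $3$. Thus $|Y_s|\le\sqrt\tau\,(X_1+X_2)$, where
\begin{align*}
X_1&=1+\chi\,,& \EE\,X_1^4&\le(1+3^{1/4})^4\le29\,,\\
X_2&=\frac{\rho+\rho'\chi}{\sqrt m}\,,& \EE\,X_2^2&\le\frac{28\,\ell}{\delta\,L}\,.
\end{align*}
The last bound uses Lemma \ref{l:radial}.

Off $A$ there are two cases. If $X_1\ge X_2$, then $4\tau X_1^2\ge|Y_s|^2>L$, so $|Y_s|^2\le16\,\tau^2X_1^4/L$. Otherwise $|Y_s|^2\le4\tau X_2^2$. Therefore,
\begin{align*}
\EE\big[|Y_s|^2\,(1-1_A)\big]\le\tau\left(\frac{464\,\tau}{L}+\frac{112\,\ell}{\delta\,L}\right).
\end{align*}
Combine this with \eqref{e:onA} and $\EE\,|Y_s|^2=(2-r^2)\,\tau$.
\end{proof}

\subsection{Directions of large covariance}

Define
\begin{align}
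B_s=\Id+\beta\,C_s\qquad\text{and}\qquad\sigma(s)=\frac1m\int\Tr\big(Q\,(\Id-B_s^{-1})\big)\in[0,1]\,.
\end{align}
Roughly, $\sigma(s)$ is the fraction of the energy of $U$ that lies in eigenspaces of $C_s$ with eigenvalue above $m/\tau$. The next estimate is the key step.

\begin{Pro}\label{p:share}
We have
\begin{align}
\int_1^2\sigma\,ds\le\frac{10\,\ell}{\tau}+\frac{1160\,\tau}{L}+\frac{280\,\ell}{\delta\,L}\,.
\end{align}
\end{Pro}

\begin{proof}
With $e_i$ an orthonormal frame on $\Sigma$, set
\begin{align*}
\Phi(s)&=\int\log\det B_s\,,\\
T(s)&=\beta\int\Tr(Q\,B_s^{-1})=\tau\,(1-\sigma(s))\,,\\
R(s)&=\sum_i\int\Tr\big(B_s^{-1}\,\nabla_{e_i}B_s\,B_s^{-1}\,\nabla_{e_i}B_s\big)\,.
\end{align*}
The function $\Phi$ is continuous on $[0,\infty)$, is $C^1$ for $s>0$, and vanishes at $0$. The entries of $B_s^{-1}$ are bounded and in $W^{1,2}$. Using them as test functions in \eqref{e:evol} gives
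\begin{align}\label{e:Phi}
\Phi'=2r^2\,T+R\,.
\end{align}

Given $x$, the vector $Y_s+Z$ is Gaussian with mean $\sqrt\beta\,U(x)$ and covariance $B_s(x)$. Let $q(x,g)$ be its density with respect to Lebesgue measure, and set $\bar q(g)=\int q(x,g)\,d\nu(x)$. The formulas for the entropy and the Fisher information of a Gaussian family give
\begin{align*}
\iint q\log\frac q{\bar q}\,d\nu\,dg=\cI(Y_s)-\frac\Phi2\qquad\text{and}\qquad
\iint\frac{|\nabla_xq|^2}{q}\,d\nu\,dg=T+\frac R2\,.
\end{align*}
In particular, the bounded function $\sqrt{q(\cdot,g)}$ is in $W^{1,2}$ for almost every $g$. Apply \eqref{e:lsi} to $q(\cdot,g)$ and integrate in $g$. Lemma \ref{l:info} and \eqref{e:Phi} then give
\begin{align}\label{e:key}
(2-r^2)\,\tau-\Phi&\le T+\frac R2+2\,(\log\lambda+\epsilon)\notag\\
&=(1-r^2)\,T+\frac{\Phi'}{2}+2\,(\log\lambda+\epsilon)\,.
\end{align}

Set $\Psi=(1-r^2)\,\tau-\Phi$. Then $\Psi(0)=0$, and $\Psi\ge0$ since $\log\det B_s\le\beta\Tr C_s$. Substituting $\Phi'=2r^2\tau-\Psi'$ in \eqref{e:key} gives
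\begin{align*}
(1-r^2)\,\tau\,\sigma+\Psi+\frac{\Psi'}{2}\le2\,(\log\lambda+\epsilon)\,.
\end{align*}
Integrate over $(0,2)$ and discard the nonnegative terms coming from $\Psi$. Since $1-r^2\ge\frac45$ on $[1,2]$, we get
\begin{align*}
\tau\int_1^2\sigma\,ds\le5\,(\log\lambda+\epsilon)\,.
\end{align*}
The proposition follows since $\log(4\lambda)\le2\ell$.
\end{proof}

\section{Bounds for the codimension}

We first count the eigenfunctions whose gradients are far from constant.

\begin{Pro}\label{p:count}
There is a universal $C_0$ so that if $u_1,\dots,u_m\in\cE$ are orthonormal and $|\int\nabla u_a|^2\le\frac12$ for every $a$, then $\log m\le2\,C_0\,\ell/\delta^4$.
\end{Pro}

\begin{proof}
We may assume that $L\ge\ell$. Apply the previous section with $\tau=\frac14\sqrt{\ell L}$.

Fix $s\in[1,2]$ for which Proposition \ref{p:xi} applies, and define
\begin{align*}
V(x,y)=D(x)^T\,B_s(x)^{-1}\big(U(y)-r\,U(x)\big)\in\RR^N\,.
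\end{align*}
Since $c\,(1+\beta c)^{-2}\le\frac1{4\beta}$ for $c\ge0$, we have
\begin{align}\label{e:V2}
\EE\,|V|^2=\int\Tr\big(D^TB_s^{-1}\,C_s\,B_s^{-1}D\big)\le\frac{m}{4\beta}=\frac{m^2}{4\tau}\,.
\end{align}
On the other hand, \eqref{e:commute} gives
\begin{align}\label{e:Vxi}
\EE\,\langle V,\xi_s\rangle=r\int\big\langle B_s^{-1}D,\,D-K_sD\big\rangle\,.
\end{align}

We bound this from below. By hypothesis, the variances of the entries of $D$ sum to at least $m/2$. Since $\frac{1-r}{1+r}\ge\frac25$, \eqref{e:gap} gives
\begin{align*}
\int\langle D,D-K_sD\rangle\ge\frac{\delta\,m}{5}\,.
\end{align*}
We also have $\|D-K_sD\|^2\le m$. Moreover, $\|D-B_s^{-1}D\|^2\le\sigma(s)\,m$ because $0\le\Id-B_s^{-1}\le\Id$. Thus, the right side of \eqref{e:Vxi} is at least $r\,m\,(\delta/5-\sqrt{\sigma(s)})$.

The Cauchy-Schwarz inequality, \eqref{e:V2} and $r^{-1}\le\e^2<8$ now give
\begin{align*}
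\frac\delta5\le\sqrt{\sigma(s)}+4\left(\frac{\EE\,|\xi_s|^2}{\tau}\right)^{\frac12}.
\end{align*}
Square this, integrate over $[1,2]$, and use Propositions \ref{p:xi} and \ref{p:share} to get
\begin{align*}
\frac{\delta^2}{25}\le\frac{52\,\ell}{\tau}+\frac{2320\,\tau}{L}+\frac{560\,\ell}{\delta\,L}
=788\,\sqrt{\frac\ell L}+\frac{560\,\ell}{\delta\,L}\,.
\end{align*}
For a large universal $C_0$, this fails whenever $L\ge C_0\,\ell/\delta^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Define $b:\cE\to\RR^N$ by $b(u)=\int\nabla u=\int u\,x$. Since the coordinates belong to $\cE$, we have
\begin{align*}
b\,b^*=\int x\otimes x=\int\Pi=S\,.
\end{align*}
Choose an orthonormal basis $u_a$ of $\cE$ that diagonalizes $b^*b$, with eigenvalues $s_a=|\int\nabla u_a|^2\in[0,1]$. The nonzero $s_a$'s are the nonzero eigenvalues of $S$, so $\sum s_a=n$ and $\sum s_a^2=|S|^2$.

Let $m$ be the number of indices with $s_a\le\frac12$. By Corollary \ref{c:tilt} and Proposition \ref{p:count},
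\begin{align*}
\dim\cE-n=\sum_a(1-s_a)\le m+2\sum_as_a\,(1-s_a)\le(\e\lambda)^{2C_0/\delta^4}+\frac{12\log\lambda}{\delta}\,.
\end{align*}
This is at most $(2\lambda)^{C/\delta^4}$ for a universal $C$. Finally, the dimension of the span of $\Sigma$ is the number of independent coordinate functions, which is at most $\dim\cE$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:generic}]
Removing a Euclidean factor changes neither the entropy nor the codimension, so we may assume that $\Sigma$ is $F$-stable. We will show that $\mu_1=1$; variations of this type are also used in \cite{CM3}.

Let $e$ be a unit vector perpendicular to the span of $\Sigma$. Given $u\in C_c^\infty$, let $\Sigma_\epsilon$ be the graph of $\epsilon\,u\,e$. For a variation $y=y'+c\,e$ of the center, with $y'\perp e$, and a variation $k$ of the scale, we have
\begin{align*}
F_{\epsilon y,1+\epsilon k}(\Sigma_\epsilon)
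&=F_{\epsilon y',1+\epsilon k}(\Sigma)+\frac{\epsilon^2\lambda}{2}\int\big(|\nabla u|^2-(u-c)^2\big)+O(\epsilon^3)\\
&\le\lambda+\frac{\epsilon^2\lambda}{2}\left(\int|\nabla u|^2-\Var(u)\right)+O(\epsilon^3)\,.
\end{align*}
Stability therefore gives $\int|\nabla u|^2\ge\Var(u)$. Now apply Theorem \ref{t:main} with $\delta=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sphere}]
The dilation $\sqrt n\,M$ is a shrinker on which $\cL=\Delta$ and $\mu_1\ge\delta$. Its entropy is $\Lambda\,\lambda(\Sp^n)\le2\Lambda$, and the eigenvalue $n$ on $M$ becomes the eigenvalue $1$. Apply Theorem \ref{t:main} and double $C$.
\end{proof}

\section{Singularities that persist}

Let $\Gamma\subset\Sp^4$ be the Veronese surface and $V\subset\RR^5$ the cone over it. We will use two standard facts about a unit-regular integral Brakke flow starting from $M$.
\begin{itemize}
\item[(A)] The Gaussian density at $(x,t)$ is at most $F_{x,2t}(M)$, and it is at least one on the support of the flow; see \cite{Hu}, \cite{W1}.
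\item[(B)] Given $\Lambda$ and $\eta$, there are $\epsilon,\rho>0$ with the following property. Suppose that $\lambda(M)\le\Lambda$, $x\in M$, and $M\cap B_1(x)$ is an $\epsilon$-Lipschitz graph over a plane through $x$. Then, for $t\le\rho^2$, the flow in $B_\rho(x)$ is a smooth $\eta$-Lipschitz graph over that plane with height at most $\eta\rho$.
\end{itemize}
Statement (B) is the pseudolocality theorem 1.5 of \cite{INS}. Its proof uses only monotonicity and local regularity, so it applies to unit-regular flows; cf. \cite{SW}.

\begin{proof}[Proof of Theorem \ref{t:persist}]
We first desingularize $V$ by adding a tube. Fix $p\in\Sp^4$ with $\pm p\notin\Gamma$ and a small cap about $p$ whose closure misses $\Gamma$. Identify the unit ball conformally with $\{x_5>0\}$ so that the cap becomes $\{x_5=0,\ x_4<0\}$. Rotating $\Gamma$ through the angle $\pi$ in the $(x_4,x_5)$-plane sweeps out an embedded $\RP^2\times[0,\pi]$. Its boundary consists of $\Gamma$ and a copy of $\Gamma$ in the cap. Extend both ends radially, smooth the result, and straighten the second end. This gives an embedded $3$-manifold $X$ that, outside a ball, is the disjoint union of $V$ and a half-cylinder with cross-section $\RP^2$ in the direction $p$.

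Next, we close up. Outside $B_{10}$, bend $V$ so that it ends, as a product, on the hyperplane $\{\langle x,p\rangle=20\}$. This can be done keeping it compact, embedded and away from the $p$-axis, since $\pm p\notin\Gamma$. Reflecting in the hyperplane gives a compact set $W$ with two conical points. For small $a>0$, replace a neighborhood of the origin by $a\,X$, continue the half-cylinder to the hyperplane, and reflect again. This gives a smooth closed embedded $M_a$ with three properties:
\begin{itemize}
\item The entropy of $M_a$ is bounded independently of $a$.
\item $M_a\to W$ as measures when $a\to0$.
\item $M_a$ agrees with $V$ in a fixed neighborhood of $\Gamma$.
\end{itemize}

Apply (B), at a small fixed scale, at the points of $\Gamma$. We get $\rho,t_0>0$, independent of $a$, so that for $t\le t_0$ the flow in the $\rho$-neighborhood of $\Gamma$ is a smooth $C^1$-small graph over $V$. Since $\lambda(V)=\frac32$ and $W=V$ in $B_{10}$, we can decrease $t_0$ so that for $t\le t_0$
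\begin{align*}
F_{x,2t}(W)&<\tfrac12&&\text{if }|x|=1\text{ and }\operatorname{dist}(x,\Gamma)\ge\rho/2\,,\\
F_{x,2t}(W)&<1.51&&\text{if }|x|\le1\,.
\end{align*}
Set $I=[t_0/2,t_0]$. For small $a$, both inequalities hold for $M_a$ and all $t\in I$. They also hold, as does the conclusion from (B), for every $M$ sufficiently close to $M_a$. This is our open set.

Fix $t\in I$. By (A) and the first inequality, the flow at time $t$ meets $\Sp^4$ only in the graphical region. The intersection is transverse and is a copy of $\RP^2$. If the flow were regular at time $t$ throughout the closed unit ball, then this $\RP^2$ would bound a compact $3$-manifold. That is impossible since its Euler characteristic is odd. Hence, there is a singular point in the ball. Its density is less than $1.51<\lambda(\Sp^1)$ by (A) and the second inequality. This proves (1).

No tangent flow at such a point is a plane of multiplicity one, by unit-regularity. The density bound rules out higher multiplicity and $\Sp^1\times\RR^2$. By White's stratification, \cite{W1}, the points where every tangent flow is a shrinking $\Sp^3$ or $\Sp^2\times\RR$ form a set of parabolic Hausdorff dimension at most one. The corresponding times have dimension at most $\frac12$ and, thus, measure zero. This proves (2).
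\end{proof}

\begin{thebibliography}{LRTV}

\bibitem[ALW]{ALW} B. Andrews, H. Li and Y. Wei, \emph{$\mathcal F$-stability for self-shrinking solutions to mean curvature flow}, Asian J. Math. 18 (2014).

\bibitem[BGL]{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[BK]{BK} J. Bernstein and D. Ketover, \emph{Willmore energy and minimal fillings}, arXiv:2610.26331.

\bibitem[BLZ]{BLZ} K. Braxton, T.-K. Lee and J. Zhu, \emph{A stable self-shrinking M\"obius bundle in $\mathbb R^4$}, arXiv:2609.19648.

\bibitem[B]{B} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. 75 (2022).

\bibitem[CLY]{CLY} S.Y. Cheng, P. Li and S.T. Yau, \emph{Heat equations on minimal submanifolds and their applications}, Amer. J. Math. 106 (1984).

\bibitem[CW]{CW} H.I. Choi and A.N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).

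\bibitem[CM1]{CM1} T.H. Colding and W.P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem[CM2]{CM2} T.H. Colding and W.P. Minicozzi II, \emph{Complexity of parabolic systems}, Publ. Math. IH\'ES 132 (2020).

\bibitem[CM3]{CM3} T.H. Colding and W.P. Minicozzi II, \emph{Entropy and codimension bounds for generic singularities}, arXiv:1906.07609.

\bibitem[GL]{GL} J. Ge and F. Li, \emph{Volume gap for minimal submanifolds in spheres, II}, arXiv:2608.21144.

\bibitem[Ha]{Ha} J. Harris, \emph{Algebraic geometry: a first course}, Springer, 1992.

\bibitem[Hu]{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[I]{I} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem[INS]{INS} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).

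\bibitem[LRTV]{LRTV} A. Louis, P. Raghavendra, P. Tetali and S. Vempala, \emph{Many sparse cuts via higher eigenvalues}, STOC 2012.

\bibitem[Mi]{Mi} L. Miclo, \emph{On hyperboundedness and spectrum of Markov operators}, Invent. Math. 200 (2015).

\bibitem[SW]{SW} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

\bibitem[St]{St} A.J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control 2 (1959).

\bibitem[WX]{WX} P. Wang and Z. Xie, \emph{Area gaps for minimal surfaces in spheres}, arXiv:2610.28317.

\bibitem[Wa]{Wa} S. Wang, \emph{Entropy rigidity for self-shrinking two-spheres in arbitrary codimension}, arXiv:2612.04083.

\bibitem[W1]{W1} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

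\bibitem[W2]{W2} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).

\end{thebibliography}

\end{document}
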